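\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\def\A{{\mathbf A}}\def\B{{\mathbf B}}\def\C{{\mathbf C}}\def\E{{\mathbf E}}
\def\G{{\mathbf G}}\def\I{{\mathbf I}}\def\J{{\mathbf J}}\def\K{{\mathbf K}}
\def\M{{\mathbf M}}\def\N{{\mathbf N}}\def\Q{{\mathbf Q}}\def\U{{\mathbf U}}
\def\V{{\mathbf V}}\def\W{{\mathbf W}}\def\X{{\mathbf X}}\def\Y{{\mathbf Y}}
\def\Z{{\mathbf Z}}\def\bH{{\mathbf H}}\def\bL{{\mathbf L}}\def\bS{{\mathbf S}}
\def\bOm{{\mathbf\Omega}}\def\bPhi{{\mathbf\Phi}}\def\bPi{{\mathbf\Pi}}
\def\bLam{{\mathbf\Lambda}}\def\zero{{\mathbf 0}}
\def\x{{\mathbf x}}\def\y{{\mathbf y}}\def\w{{\mathbf w}}\def\e{{\mathbf e}}
\def\bb{{\mathbf b}}\def\bv{{\mathbf v}}
\def\R{{\mathbb R}}\def\Cc{{\mathcal C}}\def\Kc{{\mathcal K}}
\def\tr{\mathrm{tr}}\def\rank{\mathrm{rank}}\def\diag{\mathrm{diag}}

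\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title{The Complexity of Linear Systems\\ with Small Outlying Singular Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The singular values of many linear systems form a well-conditioned cluster together with some outliers. Randomized solvers absorb $k$ \emph{large} outliers of an $n\times n$ matrix in $\tilde O(n^2+k^\omega)$ operations, far fewer than Krylov methods need. It has been open whether anything similar is possible for \emph{small} outliers.

We show that $\ell$ small outliers cost one product of an $n\times n$ and an $n\times\ell$ matrix. We solve systems with $k$ large and $\ell$ small outliers at essentially the cost of that product plus one $k\times k$ product. Conversely, any randomized algebraic solver of moderate degree and branching can be turned into algorithms that compute both products to high precision, with essentially the same number of multiplications. This holds even if the solver only halves the residual, and even if its cost grows with the logarithm of the condition number. For example, absorbing $n^{0.729}$ small outliers in $n^{2+o(1)}$ operations, which is known to be possible for large ones, would give high-precision $N\times N$ matrix multiplication with $O(N^{2.199})$ multiplications.

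Our main tool is a maximum principle: a polynomial that is cheaper than a rectangular matrix product nearly attains its local maxima at low-rank perturbations of a Schur complement.
\end{abstract}

\section{Introduction}\label{s:intro}

A dense $n\times n$ linear system $\A\x=\bb$ can be solved directly in $n^{\omega+o(1)}$ operations, where $\omega$ is the matrix multiplication exponent, or iteratively at a cost of $O(n^2)$ per step. The number of steps depends on the singular values of $\A$, and the condition number alone is a poor summary of them. Often most singular values lie in a cluster with a modest condition number $\kappa$, while $k$ lie above it and $\ell$ lie below it. Large outliers come from low-rank signal in data. Small outliers come from near-null spaces, as in discretized differential equations. In exact arithmetic, Krylov methods solve such a system with $\tilde O(k+(\ell+1)\kappa)$ matrix-vector products \cite{AL86}.

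For large outliers, reading the entries of $\A$ directly is much more powerful. Building on \cite{DY24}, Derezi\'nski, LeJeune, Needell and Rebrova \cite{DLNR} showed that $k=O(n^{0.729})$ large outliers can be absorbed within $\tilde O(\kappa n^2)$ operations, and that no method based on matrix-vector products can do this. Later work reached $\tilde O(\kappa n^2+k^\omega)$ \cite{DMY25,DS26}.

None of these methods applies to the other end of the spectrum. The problem collection of the 2025 Simons workshop on linear systems singles out small outliers as the harder case \cite[Section 2.4]{Simons26}. It notes that the Krylov bounds suggest a real asymmetry between the two ends, and that no improvement on these bounds is known with direct access to $\A$. The question is whether the asymmetry belongs to Krylov methods or to the problem itself.

In this paper we show that, for algebraic solvers, it belongs to the problem. Large outliers cost a square matrix product of size $k$. Small outliers cost a rectangular product that involves the whole matrix.

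\subsection{Main results}

Write $\Cc(n,k,\ell,\kappa,\chi)$ for the set of real $n\times n$ matrices whose singular values $\sigma_1\geq\dots\geq\sigma_n$ satisfy
\[
\sigma_1\leq\chi,\qquad \sigma_{k+1}\leq 1,\qquad \sigma_{n-\ell}\geq 1/\kappa,\qquad \sigma_n\geq 1/\chi .
\]
Here $k+\ell<n$ and $2\leq\kappa\leq\chi$, and the parameters are known to the solver. The parameter $\chi$ limits the size of the outliers and should enter running times only through $\log\chi$. Let $\omega(\lambda)$ be the exponent of multiplying an $n\times n$ by an $n\times n^\lambda$ matrix, so that $\omega=\omega(1)$. Our first result handles both kinds of outliers at the sum of their separate costs.

\begin{thm}\label{t:upper}
Fix $a,\lambda\in[0,1)$ and $\zeta>0$, and let $k\leq n^a$ and $\ell\leq n^\lambda$. Given $\A\in\Cc(n,k,\ell,\kappa,\chi)$, $\bb\in\R^n$ and $\epsilon\in(0,1)$, with probability $0.9$ we can compute $\tilde\x$ such that $\|\A\tilde\x-\bb\|\leq\epsilon\|\bb\|$, using
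\[
O\Big(\big(n^{a\omega}+\kappa\, n^{\omega(\lambda)}\big)\,n^\zeta\log^2(\chi/\epsilon)\Big)\quad\text{arithmetic operations.}
\]
\end{thm}

With the recently announced bounds $\omega\leq 9/4$ and $\omega(0.465)=2$ \cite{OAI26a,OAI26b}, the cost is almost linear in the input size for $\kappa=O(1)$, $k\leq n^{8/9}$ and $\ell\leq n^{0.465}$. None of our proofs uses these bounds.

\smallskip\noindent
\textbf{A matching lower bound.}
Our main result is that both products are necessary. We model a solver as an \emph{$(s,d)$-program} (Definition~\ref{d:program}). This is a decision tree with at most $d$ nodes, whose tests and outputs are given by polynomials of degree at most $d$ that can each be computed with $s$ multiplications and divisions. Let $R_\eta(n,n,\ell)$ be the least number of multiplications in a bilinear algorithm that computes the product of any $\Y\in\R^{n\times n}$ and $\W\in\R^{n\times\ell}$ with Frobenius error below $\eta\|\Y\|_F\|\W\|_F$.

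\begin{thm}\label{t:lower}
There is an absolute constant $C$ such that the following holds whenever $d\geq2$, $\eta\in(0,1)$ and $\log\chi\geq C\log d\,\log(nd)+C\log(1/\eta)$. Suppose that for every positive definite $\A\in\Cc(n,k,\ell,2,\chi)$ and every $\bb$, a randomized $(s,d)$-program returns $\tilde\x$ with $\|\A\tilde\x-\bb\|\leq\frac12\|\bb\|$ with probability at least $2/3$. Then
\[
s\geq\frac{R_\eta(n,n,\ell)}{C\log d}\quad\text{if }\ell\geq C\log d,
\qquad\text{and}\qquad
s\geq\frac{R_\eta(k,k,k)}{C\log d}\quad\text{if }k\geq C\log d .
\]
\end{thm}

The theorem needs only a quasi-polynomial $\chi$ when $d$ and $1/\eta$ are quasi-polynomial. It therefore applies to iterative solvers whose cost grows with $\log\chi$. To state it in terms of exponents, define
\[
\omega_*(\lambda)=\liminf_{n\to\infty}\ \log_n R_{n^{-\log n}}\big(n,n,\lceil n^\lambda\rceil\big),\qquad \omega_*=\omega_*(1).
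\]
Clearly $\omega_*(\lambda)\leq\omega(\lambda)$. An error of $n^{-\log n}$ is small enough to recover the exact product of integer matrices with $O(\log n)$-bit entries by rounding, and we know of no algorithm that gains a polynomial factor from it. A \emph{low-degree solver of exponent $c$} is a family of programs as in Theorem~\ref{t:lower}, one for each $n$ and $\chi$, with
\[
s\leq n^{c+o(1)}\log^{O(1)}\chi\qquad\text{and}\qquad\log d\leq\log^{O(1)}(n\log\chi).
\]

\begin{cor}\label{c:exponent}
Fix $a\in[0,1)$ and $\lambda\in(0,1)$, and let $k=\lceil n^a\rceil$, $\ell=\lceil n^\lambda\rceil$, $\kappa=2$. The infimum $c^*$ of the exponents of low-degree solvers satisfies
\[
\max\{a\,\omega_*,\ \omega_*(\lambda)\}\ \leq\ c^*\ \leq\ \max\{a\,\omega,\ \omega(\lambda)\}.
\]
\end{cor}

\noindent
\textbf{Separation between small and large outliers.}
A small-outlier analogue of the known results would have strong consequences for square matrix multiplication.

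\begin{cor}\label{c:separation}
Fix $\lambda\in(0,1)$. If there is a low-degree solver of exponent $2$ for $k=0$, $\ell=\lceil n^\lambda\rceil$ and $\kappa=2$, then $\omega_*\leq 6/(2+\lambda)$.
\end{cor}

For $\lambda=0.729$, the range that \cite{DLNR} obtain for large outliers, this gives $\omega_*<2.199$, which is below the announced record of $9/4$. If $\omega>2$, a solver with cost $\tilde O(n^2+\ell^\omega)$, the analogue of \cite{DS26}, gives $\omega_*\leq3\omega/(\omega+1)<\omega$. So such a solver exists only if $\omega=2$ or a tiny error makes matrix multiplication polynomially faster. The same applies to a cost of $\tilde O(\mathrm{nnz}(\A)+\ell^\omega)$.

\smallskip\noindent
\textbf{Scope.}
All results are in exact real arithmetic. The lower bound covers programs of bounded degree and branching, which include our algorithm, Krylov methods and Sketch-and-Project (see Section~\ref{s:prelim}). It does not cover pivoting, extensive data-dependent sampling or word-RAM algorithms. We do not prove that $\omega_*=\omega$, and we do not prove that the factor $\kappa$ in Theorem~\ref{t:upper} is necessary.

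\subsection{Main technical contributions}

Lower bounds in algebraic complexity usually start from an exact identity, such as the fact that the denominator of $\A^{-1}\bb$ is divisible by $\det\A$. That approach fails here for two reasons. An iterative solver is only approximately correct, and only when $\sigma_n\geq1/\chi$, so its denominators need not vanish on singular matrices. Also, divisibility cannot distinguish one small outlier from many, since matrices of corank one are dense among singular matrices. We replace the identity with two inequalities.

\smallskip\noindent
\textbf{Technical contribution 1:} \emph{A maximum principle for cheap polynomials.}
We parameterize $\A$ by an $\ell\times\ell$ Schur complement $\M$ and the remaining data $\theta$. Consider a polynomial in the entries of $\A$, restricted to a neighborhood that is much narrower in $\M$ than in $\theta$. Lemma~\ref{l:max} shows that if the polynomial is cheaper than an $m\times m\times r$ product, where $m\approx n$, then its maximum on the neighborhood is attained up to a factor of two at a perturbation of $\M$ of rank $r$. Otherwise a penalized maximizer has a gradient in $\M$ with $r$ large eigenvalues, and the third derivative at that point contains an approximate matrix product.

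\smallskip\noindent
\textbf{Technical contribution 2:} \emph{Halving the effective degree.}
A randomized solver may fail near the maximizer, so we need to pass from extreme points to typical ones. The Remez inequality does this at a loss that is exponential in the degree. Lemma~\ref{l:halve} turns the loss into progress: after a random rank-$r$ step and a polynomial rescaling, the effective degree of the polynomial halves. After $O(\log d)$ steps, every polynomial in the program is nearly constant around a singular matrix. The solution of the system is not, and this gives the contradiction.

\section{Related work}

\noindent
\textbf{Solvers that exploit outliers.}
For $\ell=0$, Theorem~\ref{t:upper} is contained in the results of \cite{DS26}. For $k=0$, it is a block Krylov method \cite{OLeary80} run with fast rectangular products and analyzed by the usual Gaussian range-finding argument \cite{HMT11}. Our preconditioner is the recursive one of \cite[Section 2.1]{DS26}. The new point in the algorithm is that this recursion stays efficient on a block of vectors (Lemma~\ref{l:slope}), which lets the two costs add.

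\smallskip\noindent
\textbf{Lower bounds for linear systems.}
Matrix-vector lower bounds appear in \cite{BHSW20,DLNR,DEM26}. They do not constrain algorithms that read the entries of $\A$. With direct access, the $k^\omega$ term was known to be necessary under the assumption that general $k\times k$ systems need $k^\omega$ operations \cite{DMY25}. Bafna and Vyas \cite{BV21} derive hardness of approximate solving from a conjecture on computing the rank. These bounds concern square problems. For small outliers, padding gives only $\ell^\omega$ from them, which is the same as for large outliers.

\smallskip\noindent
\textbf{Algebraic complexity.}
Baur and Strassen \cite{BS83} proved that the determinant is as hard as matrix multiplication, and we use their derivative inequality. Reading a matrix product off a Schur complement is classical \cite[Chapter 16]{BCS97}. The closest work to our lower bound is that of Andrews \cite{And22}, building on Andrews and Forbes \cite{AF22}. It shows that every nonzero polynomial vanishing on the matrices of rank less than $r$ is at least as hard as an $\Omega(r)\times\Omega(r)$ matrix product, in the sense of border complexity. Lemma~\ref{l:max} is a quantitative and rectangular counterpart of this theorem. Their proof uses the straightening law and a limit, whereas ours uses a Lagrange multiplier and works at a finite scale.

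\section{Preliminaries}\label{s:prelim}

\textbf{Notation.}
Matrices and vectors are bold. The norm $\|\cdot\|$ is Euclidean or spectral, and $\|\cdot\|_F$ is the Frobenius norm. We write $\M\approx_2\N$ for $\frac12\N\preceq\M\preceq2\N$. The notation $\tilde O$ hides polylogarithmic factors.

\smallskip\noindent
\textbf{Matrix multiplication.}
Let $\omega(a,b,c)$ be the exponent of an $n^a\times n^b\times n^c$ product. This function is symmetric, positively homogeneous and convex \cite{LR83}, and $\omega(\lambda)=\omega(1,1,\lambda)\geq2$. In tensor language, $R_\eta(m,m,r)$ is the least rank of a real trilinear form $T$ such that
\begin{equation}\label{eq:approx-rank}
\max\big\{|T(\X,\Y,\W)-\tr(\X^\top\Y\W)|\ :\ \|\X\|_F=\|\Y\|_F=\|\W\|_F=1\big\}<\eta,
\end{equation}
where $\Y\in\R^{m\times m}$ and $\X,\W\in\R^{m\times r}$. Splitting the arguments into blocks gives
\begin{equation}\label{eq:blocks}
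R_\eta(n,n,\ell)\leq\lceil n/m\rceil^2\,\lceil\ell/r\rceil\,R_\eta(m,m,r).
\end{equation}
The error does not grow, because $\sum_{i,j,t}\|\X_{it}\|_F\|\Y_{ij}\|_F\|\W_{jt}\|_F\leq\|\X\|_F\|\Y\|_F\|\W\|_F$.

\smallskip\noindent
\textbf{Model of computation.}
The \emph{complexity} of a polynomial is the least number of nonscalar multiplications and divisions in a straight-line program that computes it. Linear operations with arbitrary real constants are free, which only strengthens a lower bound.

\begin{dfn}\label{d:program}
An \emph{$(s,d)$-program} is a tree with at most $d$ nodes. Each internal node branches on the sign of a polynomial in the entries of $\A$ and $\bb$. Each leaf holds polynomials $y_1,\dots,y_n,q$ and returns $\y/q$, failing if $q=0$. All these polynomials have degree at most $d$ and complexity at most $s$. A \emph{randomized} program is a distribution over such trees.
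\end{dfn}

Intermediate values may have any degree. After $T$ steps, Sketch-and-Project with exact projections and oblivious sketches of size $k$ has degree $O(Tk)$, with $q$ the product of the determinants of the $T$ inverted matrices. The $T$th conjugate gradient iterate equals $\K(\K^\top\A\K)^{-1}\K^\top\bb$ for a Krylov matrix $\K$, so it has degree $O(T^2)$. Stopping tests add $O(T)$ nodes. Some limit on the tree is unavoidable: a large enough tree can find the leading bits of every entry by comparisons and then look up the answer.

\smallskip\noindent
\textbf{Polynomials.}
We use three inequalities. Let $|Q|_1$ be the sum of the absolute values of the coefficients of $Q$.

\begin{lem}\label{l:poly}
Let $Q$ be a real polynomial of degree at most $g$ in $N$ variables, and let $\|Q\|_\infty$ be the maximum of $|Q|$ on $[-1,1]^N$.
\begin{enumerate}
\item[(i)] \textnormal{(Markov inequality \cite{Kel28})} If $|Q|\leq1$ on the Euclidean unit ball, then $\|\nabla Q\|\leq g^2$ on that ball.
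\item[(ii)] \textnormal{(Remez inequality \cite{BG73})} If $S\subseteq[-1,1]^N$ has relative measure $\mu>0$, then $\|Q\|_\infty\leq(4N/\mu)^g\sup_S|Q|$.
\item[(iii)] $|Q|_1\leq(6(N+1))^g\,\|Q\|_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
For (iii), expand $Q$ in products of Chebyshev polynomials. There are at most $(N+1)^g$ products, each with coefficient sum at most $3^g$. By orthogonality, each has a coefficient of size at most $2^g\|Q\|_\infty$.
\end{proof}

The next lemma is a standard consequence of the derivative inequality.

\begin{lem}\label{l:third}
If a polynomial $f$ has complexity at most $s$, then at every point the trilinear form $\nabla^3f$ is a limit of forms of rank at most $6s$.
\end{lem}
\begin{proof}
By \cite{BS83}, all first partial derivatives of $f$ can be computed together with $3s$ nonscalar operations. Take a point at which no divisor in this program vanishes, and use subscripts for the homogeneous parts of Taylor expansions at that point. We have $(vw)_2=v_0w_2+v_2w_0+v_1w_1$ and $(v/w)_2=(v_2-(v/w)_0w_2-(v/w)_1w_1)/w_0$. By induction, the quadratic part of every computed value lies in the span of $3s$ fixed products of two linear forms. So the Hessians of all the $\partial_if$ lie in the span of $6s$ rank-one matrices, and $\nabla^3f$ has rank at most $6s$. Such points are dense, and $\nabla^3f$ is continuous.
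\end{proof}

\section{Main Algorithm and Its Guarantees}\label{s:alg}

In this section we prove Theorem~\ref{t:upper}. We may assume that $\ell=\lceil n^\lambda\rceil$ and that $a\geq\lambda$, because $\lambda\omega\leq\omega(\lambda)$.

For $0<\alpha<\beta$ and $\delta\in(0,\frac12]$, a scaled Chebyshev polynomial $\rho$ of degree $O(\sqrt{\beta/\alpha}\log(1/\delta))$ satisfies $\rho(0)=1$ and $|\rho|\leq\delta$ on $[\alpha,\beta]$. Put $\pi(t)=(1-\rho(t))/t$. If $\Z$ and $\N$ are positive definite and the eigenvalues of $\Z\N$ lie in $[\alpha,\beta]$, then $\pi(\Z\N)\Z$ is symmetric and
\begin{equation}\label{eq:cheb}
(1-\delta)\N^{-1}\preceq\pi(\Z\N)\Z\preceq(1+\delta)\N^{-1}.
\end{equation}

\begin{algorithm}[ht]
\caption{Solver for two-sided outliers}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} $\A\in\Cc(n,k,\ell,\kappa,\chi)$, vector $\bb$, accuracy parameter $\delta$;
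\State Build the operator $\Z$ of Lemma~\ref{l:precond}, and write $\C=\Z\A^\top\A$;
\State Take $\rho,\pi$ for the interval $[1/(4\kappa^2),3/2]$ and accuracy $\delta$;
\State Draw a standard Gaussian matrix $\bOm\in\R^{n\times\ell}$;
\State $\x_0\leftarrow\pi(\C)\Z\A^\top\bb$ and $\V\leftarrow\rho(\C)\bOm$;
\State $\tilde\w\leftarrow(\V^\top\A^\top\A\V+\delta^2\I)^{-1}\V^\top\A^\top(\bb-\A\x_0)$;
\State \Return $\tilde\x=\x_0+\V\tilde\w$.
\end{algorithmic}
\end{algorithm}

The operator $\Z$ removes the large outliers. It is built from the following sketching guarantee.

\begin{lem}[\cite{CNW16,Coh16}; see {\cite[Section 2.1]{DS26}}]\label{l:sketch}
For $r\leq n$ there is a distribution over matrices $\bS\in\R^{\tilde O(r)\times n}$ with the following properties. For every $\A\in\R^{n\times n'}$ with $n'\leq n$, the product $\bS\A$ costs $\tilde O(nn')$ operations. With probability $1-o(1)$, we have $\A^\top\bS^\top\bS\A+\nu\I\approx_2\A^\top\A+\nu\I$ for all $\nu\geq\frac1r\sum_{i>r}\sigma_i^2(\A)$.
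\end{lem}

A sketch with $n^{a}$ rows will be applied about $n^{(1-a)/2}$ times. The next inequality shows that this is affordable on a block of $n^\lambda$ vectors, whatever the true exponents are.

\begin{lem}\label{l:slope}
If $0\leq\lambda\leq a\leq1$, then $\omega(1,a,\lambda)+(1-a)/2\leq\omega(\lambda)$.
\end{lem}
\begin{proof}
The left side is convex in $a$, and equality holds at $a=1$, so it suffices to check $a=\lambda$. With $\tau=\lambda/(1+\lambda)$, we have
$(1,\lambda,\lambda)=\tau(1,1,\lambda)+\tau(1,\lambda,1)+(1-2\tau)(1,0,0)$.
Hence $\omega(1,\lambda,\lambda)\leq2\tau\omega(\lambda)+1-2\tau$, and
\[
\omega(\lambda)-\omega(1,\lambda,\lambda)\geq(1-2\tau)(\omega(\lambda)-1)\geq\frac{1-\lambda}{1+\lambda}\geq\frac{1-\lambda}2.\qedhere
\]
\end{proof}

\begin{lem}\label{l:precond}
In $O(n^{\max\{2,a\omega\}+\zeta})$ operations we can build a symmetric operator $\Z$ that, with probability $1-o(1)$, satisfies $\frac12(\A^\top\A+\I)^{-1}\preceq\Z\preceq\frac32(\A^\top\A+\I)^{-1}$. Applying $\Z$ to $O(\ell)$ vectors takes $O(n^{\omega(\lambda)+\zeta}\log\chi)$ operations.
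\end{lem}
\begin{proof}
Let $T=\lceil1/\zeta\rceil$, and for $0\leq t\leq T$ put $a_t=1-t(1-a)/T$ and $\nu_t=n^{1-a_t}$. Let $\A_0=\A$. For $t\geq1$, let $\A_t=\bS_t\A$ be a sketch with $r=\lceil n^{a_t}\rceil\geq k$. Since $\sum_{i>k}\sigma_i^2\leq n$, Lemma~\ref{l:sketch} gives
\[
\N_t:=\A_t^\top\A_t+\nu_t\I\approx_2\A^\top\A+\nu_t\I .
\]
We construct operators with $\frac12\N_t^{-1}\preceq\Z_t\preceq\frac32\N_t^{-1}$, and take $\Z=\Z_0$.

At the last level, let $\G=\A_T\A_T^\top+\nu_T\I$, so that $\N_T^{-1}=(\I-\A_T^\top\G^{-1}\A_T)/\nu_T$. Sketching $\A_T^\top$, with $r$ equal to its number of columns, gives $\tilde\G=\A_T\bPhi^\top\bPhi\A_T^\top+\nu_T\I\approx_2\G$. We form and invert $\tilde\G$ in $\tilde O(n^2)+n^{a\omega+o(1)}$ operations. To define $\Z_T$, replace $\G^{-1}$ in the formula for $\N_T^{-1}$ by its approximation \eqref{eq:cheb}, with preconditioner $\tilde\G^{-1}$ and accuracy $\delta_0=1/(4(\chi^2+n))$. Then $\|\Z_T-\N_T^{-1}\|\leq\delta_0\leq1/(2\|\N_T\|)$, as required.

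For $t<T$, let $\gamma=\nu_{t+1}/\nu_t=n^{(1-a)/T}$. The eigenvalues of $\Z_{t+1}\N_t$ lie in $[1/(8\gamma),6]$. So \eqref{eq:cheb} with accuracy $1/2$ defines $\Z_t$ using $O(\sqrt\gamma)$ applications of $\Z_{t+1}$ and $\N_t$.

One application of $\Z_0$ makes $O(\gamma^{(t+1)/2}\log(n\chi))$ products with the matrices of level $t$. On $O(\ell)$ vectors, each costs $n^{\omega(1,a_t,\lambda)+o(1)}$. We have $\gamma^{t/2}=n^{(1-a_t)/2}$ and $\gamma^{1/2}\leq n^{\zeta/2}$, so Lemma~\ref{l:slope} gives the stated total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $\x^*=\A^{-1}\bb$ and $\tilde\C=\Z^{1/2}\A^\top\A\Z^{1/2}$, so that $\C=\Z^{1/2}\tilde\C\Z^{-1/2}$. All eigenvalues of $\tilde\C$ are at most $3/2$, and all but the smallest $\ell$ are at least $1/(4\kappa^2)$. Let $\U\in\R^{n\times\ell}$ hold orthonormal eigenvectors for the smallest $\ell$.

The matrix $\U^\top\Z^{-1/2}\bOm$ is distributed as $(\U^\top\Z^{-1}\U)^{1/2}$ times an $\ell\times\ell$ standard Gaussian matrix, and $\Z^{-1}\succeq\frac23\I$. The smallest singular value of that Gaussian matrix is below $t/\sqrt\ell$ with probability at most $2.35t$ \cite{SST06}. So with probability $0.95$, both $\|\bOm\|$ and $\|(\U^\top\Z^{-1/2}\bOm)^{-1}\|$ are $O(n)$. Then
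\[
\w=(\U^\top\Z^{-1/2}\bOm)^{-1}\U^\top\Z^{-1/2}\x^*
\]
has norm at most $(n\chi)^{O(1)}\|\bb\|$, and $\Z^{-1/2}(\x^*-\bOm\w)$ is orthogonal to $\U$. Since $\x^*-\x_0=\rho(\C)\x^*$,
\[
\|\A(\x_0+\V\w)-\bb\|=\|\A\Z^{1/2}\rho(\tilde\C)\Z^{-1/2}(\x^*-\bOm\w)\|\leq\delta\,(n\chi)^{O(1)}\|\bb\|.
\]
The vector $\tilde\w$ minimizes $\|\A(\x_0+\V\w')-\bb\|^2+\delta^2\|\w'\|^2$ over $\w'$. Hence the residual of $\tilde\x$ is also at most $\delta(n\chi)^{O(1)}\|\bb\|$, and we choose $\delta=\epsilon/(n\chi)^{O(1)}$.

The algorithm makes $O(\kappa\log(1/\delta))$ block products with $\Z$, $\A$ and $\A^\top$. It then forms and solves one $\ell\times\ell$ system, in $n^{\omega(\lambda)+o(1)}$ operations. Applying Lemma~\ref{l:precond} with $\zeta/2$ gives the claimed cost.
\end{proof}

Algorithm~\ref{alg:main} fits Definition~\ref{d:program}. It has no branches, and it inverts only two matrices, $\tilde\G$ and $\V^\top\A^\top\A\V+\delta^2\I$. Both are positive definite, so recursive block inversion needs no pivoting and also yields their determinants \cite{Str69}. The entries of $\x_0$ and $\V$ are polynomials in $\A$, $\bb$ and $\tilde\G^{-1}$ of degree $(n\kappa\log(\chi/\epsilon))^{O(1)}$. Let $q$ be the second determinant times a power of $\det\tilde\G$ that clears all denominators. Then $q$ and $q\tilde\x$ are polynomials of degree $(n\kappa\log(\chi/\epsilon))^{O(1)}$, and they are computed within the same cost.

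\section{Maximum Principle via Schur Complements}\label{s:max}

In this section and the next, $1\leq r<\ell\leq n/4$, and we set $p=n-\ell$ and $m=\lfloor(n-3\ell)/2\rfloor$. The right-hand side is $\bb=\e_n$.

\smallskip\noindent
\textbf{Hard instances.}
A point $z=(\theta,\M)$ consists of a symmetric $\M\in\R^{\ell\times\ell}$ and a pair $\theta=(\bH,\E)$, where $\bH\in\R^{p\times p}$ is symmetric and $\E\in\R^{p\times\ell}$. With $\B=\frac34\I+\bH$, define
\[
\A(z)=\begin{bmatrix}\B&\B\E\\ \E^\top\B&\M+\E^\top\B\E\end{bmatrix}
=\bL^\top\begin{bmatrix}\B&\zero\\ \zero&\M\end{bmatrix}\bL,
\qquad\text{where}\quad
\bL=\begin{bmatrix}\I&\E\\ \zero&\I\end{bmatrix}.
\]
Thus $\M$ is the Schur complement of $\B$. If $\|\bH\|,\|\E\|,\|\M\|\leq1/20$ and $\M\succ\zero$, then $\|\bL\|^2,\|\bL^{-1}\|^2\leq1.11$. In that case $\A(z)$ is positive definite and
\begin{equation}\label{eq:spectrum}
\text{its top $p$ eigenvalues lie in }[\tfrac12,1],\qquad\lambda_{\min}(\A(z))\geq\lambda_{\min}(\M)/1.11 .
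\end{equation}

Let $\|\theta\|^2=\|\bH\|_F^2+\|\E\|_F^2$, and define a body and an anisotropic dilation by
\[
\Kc=\{(\theta,\M):\|\theta\|\leq1,\ \|\M\|_F\leq1\},\qquad\Delta_u(\theta,\M)=(u\theta,u^4\M).
\]
Put $D=4d$ and $u_0=\eta/(100nD^8)$.

\begin{lem}[Maximum principle]\label{l:max}
Let $f(\A,\bb)$ be a polynomial of degree at most $d$ and complexity at most $s$, where $6s<R_\eta(m,m,r)$. Put $F(z)=f(\A(z),\e_n)$. Let $z_0$ be any point whose component $\bH$ has norm at most $1/40$, and let $0<u\leq u_0$. Then $P(z)=F(z_0+\Delta_uz)$ satisfies
\begin{equation}\label{eq:max}
\max_{z\in\Kc}|P(z)|\ \leq\ 2\max\big\{|P(z)|\ :\ z=(\theta,\M)\in\Kc,\ \rank(\M)\leq r\big\}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that \eqref{eq:max} fails. Scale $f$ so that $\max_\Kc|P|=1$. Then $|P|<1/2$ at every point of $\Kc$ with $\rank(\M)\leq r$. The degree of $P$ is at most $D$. Applying Lemma~\ref{l:poly}(i) in $\M$, and repeatedly in $\theta$, shows that on $\Kc$
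\[
\|\nabla_\M P\|_F\leq D^2,\qquad\|\nabla_\theta^iP\|\leq D^{2i}\quad(i=1,2,3),
\]
where higher derivatives are measured on unit vectors.

\emph{Step 1: a gradient of large rank.}
Let $z_*=(\theta_*,\M_*)$ maximize $|P(z)|-\frac14\|\M\|_F^2$ over $\Kc$. Then $|P(z_*)|\geq3/4$, and after changing the sign of $f$ we may assume $P(z_*)>0$. The first-order condition in $\M$ reads
\[
\nabla_\M P(z_*)=(\tfrac12+\nu)\M_*\quad\text{for some }\nu\geq0 .
\]
Let $\M'$ be a best symmetric approximation of $\M_*$ of rank at most $r$. Then $(\theta_*,\M')\in\Kc$, so $|P(\theta_*,\M')|<1/2$. Therefore $\|\M_*-\M'\|_F\geq1/(4D^2)$, and $\sigma_r(\M_*)\geq1/(4D^2\sqrt\ell)$.

Let $\bar z=z_0+\Delta_uz_*$, with components $\bar\theta,\bar\B,\bar\E,\bar\M$, and let $\G=\nabla_\M F(\bar z)$. Let $\Q\in\R^{\ell\times r}$ hold orthonormal eigenvectors of $\G$ for the $r$ eigenvalues of largest modulus, and put $\bLam=\Q^\top\G\Q$. Undoing the dilation gives
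\begin{equation}\label{eq:scales}
\|\bLam^{-1}\|\leq8D^2\sqrt\ell\,u^4,\qquad\|\nabla_\theta^iF(\bar z)\|\leq(D^2/u)^i\quad(i=1,2,3).
\end{equation}
Also $\|\bar\B-\frac34\I\|\leq1/20$, so $\|\bar\B^{-1}\|\leq3/2$.

\emph{Step 2: a perturbation that hides a product.}
The orthogonal complement of the columns of $\bar\E$ and $\bar\B\bar\E$ has dimension at least $p-2\ell\geq2m$. Take an orthonormal eigenbasis of the compression of $\bar\B$ to this subspace, and let $\U_1,\U_2\in\R^{p\times m}$ consist of disjoint sets of its vectors. Then
\[
\U_i^\top\bar\E=\U_i^\top\bar\B\bar\E=\zero\quad(i=1,2),\qquad\U_1^\top\U_2=\U_1^\top\bar\B\U_2=\zero .
\]
For $\X,\W\in\R^{m\times r}$ and $\Y\in\R^{m\times m}$, put
\[
\J=(\U_1\X+\U_2\W)\Q^\top,\qquad\bH'=\U_1\Y\U_2^\top+\U_2\Y^\top\U_1^\top,\qquad
\A'=\A(\bar z)+\begin{bmatrix}\bH'&\bar\B\J\\ \J^\top\bar\B&\zero\end{bmatrix}.
\]
The matrix $\A'$ is an affine function of $(\X,\Y,\W)$. Let $T(\X,\Y,\W)$ be the part of $f(\A',\e_n)$ that is linear in each of the three arguments. It is a restriction of $\nabla^3f$, so by Lemma~\ref{l:third} it is a limit of forms of rank at most $6s$.

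We now compute $T$ in the coordinates $z$. We have $\bH'\bar\E=\zero$ and $\J^\top\bar\B\bar\E=\zero$. Multiplying out the blocks then shows that, for small arguments, $\A'=\A(z)$ with
\[
\B=\bar\B+\bH',\qquad\E=\bar\E+\B^{-1}\bar\B\J,\qquad\M=\bar\M-\J^\top\bar\B\B^{-1}\bar\B\J .
\]
Write $\equiv$ for equality of Taylor series modulo terms of degree at least two in one of $\X,\Y,\W$. We have $\B^{-1}\bar\B\equiv\I-\bar\B^{-1}\bH'$. We also have $\J^\top\bar\B\J\equiv\zero$, because $\U_1^\top\bar\B\U_2=\zero$. Hence
\begin{align*}
\M&\equiv\bar\M+\J^\top\bH'\J=\bar\M+\Q\big(\X^\top\Y\W+\W^\top\Y^\top\X\big)\Q^\top,\\
\theta&\equiv\bar\theta+\theta_X+\theta_Y+\theta_W+\theta_{XY}+\theta_{YW},
\end{align*}
where
\begin{gather*}
\theta_X=(\zero,\U_1\X\Q^\top),\qquad\theta_Y=(\bH',\zero),\qquad\theta_W=(\zero,\U_2\W\Q^\top),\\
\theta_{XY}=(\zero,-\bar\B^{-1}\U_2\Y^\top\X\Q^\top),\qquad\theta_{YW}=(\zero,-\bar\B^{-1}\U_1\Y\W\Q^\top).
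\end{gather*}
The perturbation of $\M$ is already trilinear, so it enters $T$ only through the gradient $\G$. With all derivatives taken at $\bar z$,
\[
T=2\,\tr(\bLam\X^\top\Y\W)+\nabla_\theta^3F[\theta_X,\theta_Y,\theta_W]+\nabla_\theta^2F[\theta_{XY},\theta_W]+\nabla_\theta^2F[\theta_{YW},\theta_X].
\]

\emph{Step 3: the error.}
Let $\X,\Y,\W$ have unit Frobenius norm. Then $\|\theta_X\|=\|\theta_W\|=1$, and the other three vectors have norm at most $3/2$. By \eqref{eq:scales}, the last three terms of $T$ sum to at most $5D^6/u^3$ in absolute value. Substituting $\frac12\X\bLam^{-1}$ for $\X$ gives
\[
\big|T(\tfrac12\X\bLam^{-1},\Y,\W)-\tr(\X^\top\Y\W)\big|\leq\tfrac12\cdot8D^2\sqrt\ell\,u^4\cdot\frac{5D^6}{u^3}=20D^8\sqrt\ell\,u\leq\frac\eta5 .
\]
Condition \eqref{eq:approx-rank} is open, so some form of rank at most $6s$ satisfies it. This contradicts $6s<R_\eta(m,m,r)$.
\end{proof}

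\section{Degree Reduction via Random Low-Rank Steps}\label{s:degree}

The coordinates of $z$ are the entries of $\E$ and the upper-triangular entries of $\bH$ and $\M$. There are fewer than $n^2$ of them. The \emph{cube} is the set on which they all lie in $[-1,1]$. It contains $\Kc$, and $\Kc$ contains the cube scaled by $1/n$.

Give weight $1$ to the coordinates of $\theta$ and weight $4$ to those of $\M$. For $P=\sum_\alpha c_\alpha z^\alpha$, let $w(\alpha)$ be the total weight of $z^\alpha$, and define
\[
|P|_t=\sum_\alpha|c_\alpha|\,t^{w(\alpha)}=|P\circ\Delta_t|_1 .
\]
Fix a failure probability $\mu\in(0,1)$, and put
\[
\Gamma=10^6n^{15}/\mu^2,\qquad h=(2\Gamma)^2 .
\]
We say that $P$ has \emph{effective degree} at most $e$ if $|P|_h\leq h^e|P|_1$. A \emph{random step} is a point $\xi=(\theta,\V\V^\top/r)$, where the coordinates of $\theta$ and the entries of $\V\in\R^{\ell\times r}$ are independent and uniform in $[-1,1]$. It lies in the cube, and its component $\M$ is positive semidefinite of rank at most $r$.

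\begin{lem}\label{l:halve}
Let $P\neq0$ satisfy \eqref{eq:max} and have effective degree at most $e$, where $e\geq1$. Let $\xi$ be a random step. With probability at least $1-\mu$, the polynomial $P'(z)=P(\xi+\Delta_{1/h}z)$ has effective degree at most $e/2$.
\end{lem}

\begin{proof}
Normalize $|P|_1=1$. We first show that $|P(\xi)|\geq\Gamma^{-e}$ with probability at least $1-\mu$.

Let $P_{\rm lo}$ consist of the terms of $P$ with weight at most $2e$. The remaining terms satisfy
\begin{equation}\label{eq:tail}
|P-P_{\rm lo}|_1\leq h^{-2e}|P|_h\leq h^{-e}.
\end{equation}
So $|P_{\rm lo}|_1\geq1/2$, and $P_{\rm lo}$ differs from $P$ by at most $h^{-e}$ on the cube. Lemma~\ref{l:poly}(iii), applied to $P_{\rm lo}(z/n)$, gives $\max_\Kc|P_{\rm lo}|\geq\frac12(6n^3)^{-2e}$. By \eqref{eq:max} and \eqref{eq:tail}, there is a point $z'=(\theta',\M')\in\Kc$ with $\rank(\M')\leq r$ and
\[
|P_{\rm lo}(z')|\geq\tfrac14(6n^3)^{-2e}-\tfrac32h^{-e}\geq\tfrac18(6n^3)^{-2e}.
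\]

Let $Q(\theta,\V)=P_{\rm lo}(\theta,\V\V^\top/r)$. This polynomial has degree at most $2e$ and fewer than $n^2$ variables. The matrix $\M'$ may be indefinite, but its eigendecomposition gives $\M'=\V'\V'^\top/r$ for a complex matrix $\V'$ with entries of modulus at most $\sqrt r$. Hence $|P_{\rm lo}(z')|=|Q(\theta',\V')|\leq n^e|Q|_1$. By Lemma~\ref{l:poly}(iii), $\|Q\|_\infty\geq(6n^2)^{-2e}|Q|_1$. By Lemma~\ref{l:poly}(ii), with probability at least $1-\mu$,
\[
|P_{\rm lo}(\xi)|\geq\frac12\Big(\frac\mu{4n^2}\Big)^{2e}\|Q\|_\infty
\geq\frac1{16}\Big(\frac{\mu^2}{20736\,n^{15}}\Big)^e\geq2\Gamma^{-e},
\]
where the last inequality uses $e\geq1$. With \eqref{eq:tail}, this gives $|P(\xi)|\geq\Gamma^{-e}$.

It remains to bound $|P'|_h$. Every coordinate of $\xi$ is at most $1$ in absolute value, so
\[
|P'|_h=|P(\xi+\cdot\,)|_1\leq|P|_2 .
\]
Let $\tau=\log2/\log h\in(0,1)$. Jensen's inequality with the weights $|c_\alpha|$ gives $|P|_2\leq|P|_h^\tau\leq2^e$. Therefore
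\[
|P'|_h\leq2^e\leq(2\Gamma)^e\,|P(\xi)|=h^{e/2}|P'(0)|\leq h^{e/2}|P'|_1 .\qedhere
\]
\end{proof}

We now iterate. Let $j=\lceil\log_2D\rceil+1$ and $u_i=u_0h^{-i}$. Draw independent random steps $\xi_0,\dots,\xi_{j-1}$, and set
\begin{equation}\label{eq:walk}
z_i=\sum_{t<i}\Delta_{u_t}\xi_t\qquad(0\leq i\leq j).
\end{equation}
Each component of $z_i$ has spectral norm at most $2nu_0\leq1/50$.

\begin{lem}\label{l:flat}
Let $f$ and $F$ be as in Lemma~\ref{l:max}. With probability at least $1-j\mu$,
\[
|F(z_j+\Delta_{u_j}z)-F(z_j)|\leq\tfrac1{100}|F(z_j)|\qquad\text{for all $z$ in the cube.}
\]
\end{lem}
\begin{proof}
The claim is trivial if $F=0$. Otherwise the polynomials $P_i(z)=F(z_i+\Delta_{u_i}z)$ are nonzero, and $P_{i+1}(z)=P_i(\xi_i+\Delta_{1/h}z)$. Each of them satisfies \eqref{eq:max}, by Lemma~\ref{l:max}.

Every monomial in an entry of $\A(z)$ has weight at most $4$. So $P_0$ has effective degree at most $D\leq2^{j-1}$. Apply Lemma~\ref{l:halve} to $P_i$ with $e=2^{j-1-i}$, conditionally on the earlier steps, for $i=0,\dots,j-1$. With probability at least $1-j\mu$, the effective degree of $P_j$ is at most $1/2$.

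Let $\Sigma=|P_j-P_j(0)|_1$. Then $h\Sigma\leq|P_j|_h\leq h^{1/2}(|P_j(0)|+\Sigma)$, so $\Sigma\leq|P_j(0)|/100$. On the cube, $|P_j(z)-P_j(0)|\leq\Sigma$.
\end{proof}

\section{Completing the Proofs of Main Results}\label{s:complete}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
\emph{Small outliers.}
The class only shrinks when $k$ or $\ell$ is decreased. So we may take $k=0$ and replace $\ell$ by $\min\{\ell,\lfloor n/4\rfloor\}$, which by \eqref{eq:blocks} changes $R_\eta(n,n,\ell)$ by at most a constant factor. Let $j$ be as in Section~\ref{s:degree}, and set
\[
r=\Big\lfloor\frac\ell{100j}\Big\rfloor,\qquad\mu=\frac1{10jd(n+1)} .
\]
For large $C$ we have $r\geq1$. Also $m=\Omega(n)$ and $\ell/r=O(\log d)$. By \eqref{eq:blocks}, it suffices to prove $6s\geq R_\eta(m,m,r)$. Suppose that this fails.

Draw $z_j=(\bar\theta,\bar\M)$ as in \eqref{eq:walk}, independently of the randomness of the program. The matrix $\bar\M$ is positive semidefinite, with rank at most $jr\leq\ell/100$. Put $t=u_j^4$, and consider the two inputs
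\[
\A_\tau=\A(\bar\theta,\bar\M+\tau\I),\qquad\tau\in\{t,\,t/10\},\qquad\bb=\e_n .
\]
Both have the form $\A(z_j+\Delta_{u_j}z)$ with $z$ in the cube. We have
\[
\log(12/t)=O\big(j\log h+\log(1/u_0)\big)=O\big(\log d\,\log(nd)+\log(1/\eta)\big),
\]
so $t/12\geq1/\chi$ for large $C$. By \eqref{eq:spectrum}, both inputs are positive definite members of $\Cc(n,0,\ell,2,\chi)$. Let $\bPi$ be the orthogonal projection onto the kernel of $\bar\M$. We consider three events.
\begin{enumerate}
\item The program succeeds on both inputs. This has probability at least $1/3$.
\item The conclusion of Lemma~\ref{l:flat} holds for every polynomial in the tree. There are at most $d(n+1)$ of them, so this fails with probability at most $1/10$.
\item $\|\bPi\e_\ell\|^2\geq9/10$. The law of $\bar\M$ is invariant under permutations of the coordinates, so the expectation of $\|(\I-\bPi)\e_\ell\|^2$ is at most $1/100$. By Markov's inequality, this event fails with probability at most $1/10$.
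\end{enumerate}
All three events therefore hold for some outcome. Fix one, and let $\x_\tau$ be the output on $\A_\tau$.

By the second event, every test has the same sign on the two inputs, so they reach the same leaf. At that leaf, each of $y_1,\dots,y_n,q$ is within one percent of its value at $z_j$. Hence
\begin{equation}\label{eq:same}
\|\x_{t/10}\|\leq(101/99)^2\,\|\x_t\|<1.1\,\|\x_t\| .
\end{equation}

On the other hand, the first event and \eqref{eq:spectrum} give $\|\x_\tau\|\leq\frac32\|\A_\tau^{-1}\|\leq2/\tau$. For a lower bound, let $\bv=\bPi\e_\ell/\|\bPi\e_\ell\|$ and $\w=(-\bar\E\bv,\bv)$. The factorization of $\A_\tau$ gives $\A_\tau\w=(\zero,\tau\bv)$. Also $\|\w\|\leq1.01$ and $\w^\top\bb=\|\bPi\e_\ell\|\geq0.94$. Thus
\[
\tau\|\x_\tau\|\geq|\w^\top\A_\tau\x_\tau|\geq\w^\top\bb-\|\w\|\,\|\A_\tau\x_\tau-\bb\|\geq0.4 .
\]
It follows that $\|\x_{t/10}\|\geq4/t\geq2\|\x_t\|$, which contradicts \eqref{eq:same}.

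\emph{Large outliers.}
Let $\A'\in\Cc(k,0,k-1,2,\chi)$ be positive definite. Then $\diag(\chi\A',\I_{n-k})$ has eigenvalues in $[1,\chi]$ and belongs to $\Cc(n,k,\ell,2,\chi)$. Run the program on this matrix with right-hand side $(\bb',\zero)$, and multiply the first $k$ coordinates of the output by $\chi$. This is a randomized $(s,d)$-program that solves $\A'\x=\bb'$ to relative residual $1/2$. The first part of the proof gives $s=\Omega(R_\eta(k,k,k-1)/\log d)$, and $R_\eta(k,k,k)\leq2R_\eta(k,k,k-1)$ by \eqref{eq:blocks}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:exponent} and~\ref{c:separation}]
The upper bound on $c^*$ follows from Theorem~\ref{t:upper} and the last paragraph of Section~\ref{s:alg}.

Now take a low-degree solver of exponent $c$. Set $\eta=\exp(-\log^3n)$ and $\log\chi=\log^{c'}n$, where $c'$ is a large enough constant. Then $\log d$ is bounded by a power of $\log n$ that does not depend on $c'$. So Theorem~\ref{t:lower} applies for all large $n$, and gives
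\[
R_\eta(n,n,\ell)\leq n^{c+o(1)},\qquad\text{and, if }a>0,\qquad R_\eta(k,k,k)\leq n^{c+o(1)} .
\]
Since $R_\eta$ is nonincreasing in $\eta$, this proves Corollary~\ref{c:exponent}.

For Corollary~\ref{c:separation}, we obtain a form of rank $n^{2+o(1)}$ whose coefficients are within $\eta$ of those of the $n\times n\times\ell$ product. Take the tensor product of its three cyclic permutations. The result has rank $n^{6+o(1)}$. It approximates the $N\times N\times N$ product, where $N=n^2\ell$, with error $n^{O(1)}\eta<N^{-\log N}$. Hence $\omega_*\leq6/(2+\lambda)$.
\end{proof}

\section{Conclusions}

For low-degree solvers and a well-conditioned cluster, we have determined the cost of outlying singular values, up to the possible gap between exact and high-precision matrix multiplication. Large outliers cost a $k\times k\times k$ product, and small outliers cost an $n\times n\times\ell$ product. The advantage of sketching over block Krylov methods is therefore specific to the top of the spectrum, unless the known bounds for matrix multiplication can be improved. It remains open whether the cluster condition number must multiply the cost of small outliers, whether our lower bound holds for polynomially bounded $\chi$, and whether it extends to the word-RAM model.

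\begin{thebibliography}{BHSW20}\small

\bibitem[AB+26]{Simons26}
N.~Amsel, Y.~Baumann, P.~Beckman, P.~B\"urgisser, et al.
Linear systems and eigenvalue problems: Open questions from a Simons workshop. arXiv:2602.05394, 2026.

\bibitem[AF22]{AF22}
R.~Andrews and M.~A. Forbes.
Ideals, determinants, and straightening: Proving and using lower bounds for polynomial ideals. In \emph{STOC}, 2022.

\bibitem[AL86]{AL86}
O.~Axelsson and G.~Lindskog.
On the rate of convergence of the preconditioned conjugate gradient method. \emph{Numerische Mathematik}, 48:499--523, 1986.

\bibitem[And22]{And22}
R.~Andrews.
On matrix multiplication and polynomial identity testing. In \emph{FOCS}, 2022. arXiv:2208.01078.

\bibitem[BCS97]{BCS97}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi.
\emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem[BG73]{BG73}
Yu.~A. Brudnyi and M.~I. Ganzburg.
On an extremal problem for polynomials in $n$ variables. \emph{Mathematics of the USSR-Izvestiya}, 7:345--356, 1973.

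\bibitem[BHSW20]{BHSW20}
M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth.
The gradient complexity of linear regression. In \emph{COLT}, 2020.

\bibitem[BS83]{BS83}
W.~Baur and V.~Strassen.
The complexity of partial derivatives. \emph{Theoretical Computer Science}, 22:317--330, 1983.

\bibitem[BV21]{BV21}
M.~Bafna and N.~Vyas.
Optimal fine-grained hardness of approximation of linear equations. In \emph{ICALP}, 2021.

\bibitem[CNW16]{CNW16}
M.~B. Cohen, J.~Nelson, and D.~P. Woodruff.
Optimal approximate matrix product in terms of stable rank. In \emph{ICALP}, 2016.

\bibitem[Coh16]{Coh16}
M.~B. Cohen.
Nearly tight oblivious subspace embeddings by trace inequalities. In \emph{SODA}, 2016.

\bibitem[DEM26]{DEM26}
M.~Derezi\'nski, E.~N. Epperly, and R.~A. Meyer.
The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.

\bibitem[DLNR24]{DLNR}
M.~Derezi\'nski, D.~LeJeune, D.~Needell, and E.~Rebrova.
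Fine-grained analysis and faster algorithms for iteratively solving linear systems. arXiv preprint, May 2024.

\bibitem[DMY25]{DMY25}
M.~Derezi\'nski, C.~Musco, and J.~Yang.
Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. In \emph{SODA}, 2025.

\bibitem[DS26]{DS26}
M.~Derezi\'nski and A.~Sidford.
Approaching optimality for solving dense linear systems with low-rank structure. In \emph{SODA}, 2026. arXiv:2507.11724.

\bibitem[DY24]{DY24}
M.~Derezi\'nski and J.~Yang.
Solving dense linear systems faster than via preconditioning. In \emph{STOC}, 2024.

\bibitem[HMT11]{HMT11}
N.~Halko, P.-G. Martinsson, and J.~A. Tropp.
Finding structure with randomness: Probabilistic algorithms for constructing approximate matrix decompositions. \emph{SIAM Review}, 53:217--288, 2011.

\bibitem[Kel28]{Kel28}
O.~D. Kellogg.
On bounded polynomials in several variables. \emph{Mathematische Zeitschrift}, 27:55--64, 1928.

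\bibitem[LR83]{LR83}
G.~Lotti and F.~Romani.
On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoretical Computer Science}, 23:171--185, 1983.

\bibitem[O'L80]{OLeary80}
D.~P. O'Leary.
The block conjugate gradient algorithm and related methods. \emph{Linear Algebra and its Applications}, 29:293--322, 1980.

\bibitem[Ope26a]{OAI26a}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Ope26b]{OAI26b}
OpenAI.
Complex matrix multiplication below 2.258 and rectangular bounds. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[SST06]{SST06}
A.~Sankar, D.~A. Spielman, and S.-H. Teng.
Smoothed analysis of the condition numbers and growth factors of matrices. \emph{SIAM Journal on Matrix Analysis and Applications}, 28:446--476, 2006.

\bibitem[Str69]{Str69}
V.~Strassen.
Gaussian elimination is not optimal. \emph{Numerische Mathematik}, 13:354--356, 1969.

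\end{thebibliography}
\end{document}
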